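# The Einstein relation for exclusion among random conductances, and its failure in large volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the weak-field current of one-dimensional exclusion processes among i.i.d. conductances, on a ring of size $N$ with field $\varepsilon\gg N^{-1}$. The answer depends on $\kappa=\lim\varepsilon\log N$. It is the Green–Kubo conductivity if $\kappa=0$, and is otherwise given by a min–max formula in the exponential moments of the disorder. In particular, the Einstein relation fails if the thermodynamic limit is taken first. We also derive the Euler hydrodynamic limit, past shocks. The drift can be any random local function, so we assume neither attractiveness nor knowledge of the invariant measures.

**Contents.** 1. Introduction. 2. The model and main results. 3. Notation. 4. Outline of the main arguments. 5. Proof of Theorem 2.3. 6. Proofs of Proposition 2.2 and Corollaries 2.4 and 2.5. 7. Homogenization tools. 8. Proof of Proposition 5.2. Appendix A. General estimates.

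## 1. Introduction

The *Einstein relation* predicts that a lattice gas of density $\rho$, driven by a small field $\varepsilon$, carries the stationary current
$$
j=\varepsilon\,\sigma(\rho)+o(\varepsilon),\qquad \sigma(\rho)=D(\rho)\chi(\rho). \tag{1.1}
$$
Here $D$ and $\chi$ are the equilibrium diffusivity and compressibility, and $\sigma$ is the Green–Kubo conductivity; see [KLS]. In a fixed finite system, linear response is elementary perturbation theory. The real question is whether it survives when the system grows with, or before, $1/\varepsilon$. The driven stationary state is then unknown, and it need not be close to equilibrium.

In this paper, we answer this question for exclusion among random conductances in one dimension. The basic example is as follows.

1. Each bond $\{x,x+1\}$ of a ring of $N$ sites carries a resistance $r_x$. These are i.i.d., non-constant, and bounded away from $0$ and $\infty$. Let $r_{\max}$ be their essential supremum.
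2. A particle crosses this bond to the right at rate $r_x^{-1}(1+\varepsilon/2)$ and to the left at rate $r_x^{-1}(1-\varepsilon/2)$, if the target site is empty.

For this model $D=1/\mathbb E r$ by [N, F], so $\sigma(\rho)=\rho(1-\rho)/\mathbb E r$. We prove the following trichotomy as $\varepsilon\to0$ and $N\varepsilon\to\infty$.

1. If $\varepsilon\log N\to0$, then $j/\varepsilon\to\sigma(\rho)$.
2. If $\varepsilon\log N\to\kappa\in(0,\infty)$, then $j/\varepsilon\to\min\{\sigma(\rho),J_\kappa\}$. The constant $J_\kappa$ is explicit and lies strictly between $1/(4r_{\max})$ and $1/(4\mathbb E r)$.
3. If $\varepsilon\log N\to\infty$, in particular if $N\to\infty$ first, then $j/\varepsilon\to\min\{\sigma(\rho),1/(4r_{\max})\}$.

*Thus (1.1) holds at all densities if and only if $\log N\ll1/\varepsilon$.* Theorem 2.3 replaces the field by an arbitrary random drift that depends on the nearby particles, and it also gives the hydrodynamic limit.

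### 1.1. Background

For a single particle in a random medium, the Einstein relation is a theorem in considerable generality [GMP]. It was proved for one-dimensional Mott hopping in [FGS], where the underlying exclusion process is replaced by one walker. For the model above, expansion in $\varepsilon$ at fixed $N$ gives the Green–Kubo coefficient [SA]. We know of no earlier determination of the response of a disordered exclusion process in the other order of limits.

At fixed asymmetry, Euler limits are known for attractive disordered systems [Se, BGRS], but their flux is not explicit. Physicists predicted that long slow stretches cut a plateau into this flux [TB, K, HS]. For the totally asymmetric process, the plateau was proved by Sly [Sl] and by Bahadoran and Bodineau [BB]. The paper [BB] is the closest to ours. Under a condition on the disorder, it shows that the flux tends to a truncated parabola as the defects become dilute. Both proofs use last passage percolation, which is unavailable once particles can jump backwards. Our disorder need not be dilute, and we also find the dependence on the system size.

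Without attractiveness, the classical way past shocks is compensated compactness [FT]. It uses explicit invariant measures and, in our normalization, requires $\varepsilon\ll N^{-1/2}$.

#### 1.1.1. Homogenization and the large-deviation perspective

The density relaxes over lengths of order $1/\varepsilon$. An atypical stretch of environment of that length has probability $e^{-O(1)/\varepsilon}$, so the ring contains such stretches once $\log N$ is of order $1/\varepsilon$. In one dimension all the current must pass through them. Homogenization therefore describes the bulk of the ring, but it does not determine the current.

#### 1.1.2. The methods in this paper

The proof has three steps.

1. We prove a comparison principle between the height function and strict supersolutions of a lattice Hamilton–Jacobi equation. It holds in every environment and for all times, although the dynamics need not preserve any order.
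2. We build supersolutions with a prescribed mean slope from a random recursion.
3. We show that the resulting upper and lower bounds on the flux agree.

In step 1, a corrector is built from the unperturbed generator and the drift is treated as an error in Itô's formula, so no invariant measure is needed. This device was used for general speed-change drifts by Yang [Y]. We place the corrector inside an exponential test function, as in [E, FK]. The recursion in step 2 is the weak-field form of the mean-field map of [TB, HS]. Joining solutions of a random ODE into sub- and supersolutions is also the method of [D, KY] for viscous Hamilton–Jacobi equations. Step 3 uses the $h$-extrema of Neveu and Pitman [NP].

### 1.2. What remains open

All our results concern $\varepsilon\to0$. We do not prove an exact plateau at fixed $\varepsilon$. We also do not treat random site energies, whose diffusive limit is a non-gradient problem [FM, Q], or dimensions $d\geq2$.

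## 2. The model and main results

Fix an integer $R\geq1$ and a constant $\Lambda\geq1$. Let $\omega_x=(r_x,\mathfrak a_x)$, for $x\in\mathbb T_N=\mathbb Z/N\mathbb Z$, be i.i.d. copies of $\omega=(r,\mathfrak a)$, where
$$
r\in[\Lambda^{-1},\Lambda],\qquad \mathfrak a:\{0,1\}^{\{-R,\dots,R\}}\to[-\Lambda,\Lambda].
$$
The law of $\omega$ is arbitrary and fixed. Set $c_x=1/r_x$. For $0<\varepsilon<1/(2\Lambda)$, the process $\eta_t\in\{0,1\}^{\mathbb T_N}$ has generator
$$
\mathscr Lf(\eta)=\sum_{x\in\mathbb T_N}c_x\big(1+\varepsilon\,\mathfrak a_x(\tau_x\eta)\big)\big(f(\eta^{x,x+1})-f(\eta)\big).
$$
Here $(\tau_x\eta)_y=\eta_{x+y}$, and $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. The basic example is $\mathfrak a(\eta)=\frac12(\eta_0-\eta_1)$.

With $k$ particles there is a unique stationary measure. Let $j_{N,\varepsilon}(k)$ be its mean current through a bond; this is a function of the environment.

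Extend $\omega_x$ and $\eta$ periodically to $\mathbb Z$. The *height function* is defined by $h_t(x-1)-h_t(x)=\eta_t(x)$, with $h_t(0)$ equal to the net number of jumps from $0$ to $1$ up to time $t$. Interpolating linearly in space, set
$$
\mathbf h^N(t,X)=N^{-1}h_{Nt/\varepsilon}(NX).
$$
We consider any sequence of pairs $(N,\varepsilon)$ such that
$$
\varepsilon\to0,\qquad N\varepsilon\to\infty,\qquad\varepsilon\log N\to\kappa\in[0,\infty]. \tag{2.1}
$$

We now define the limiting flux. For $u\in[0,1]$, let $F(\omega,u)$ be the mean of $\mathfrak a(\eta)(\eta_0-\eta_1)$ under the Bernoulli product measure of density $u$. It vanishes at $u=0$ and $u=1$, and we extend it by zero to $\mathbb R$. Put $\sigma(u)=\mathbb EF(\omega,u)/\mathbb Er$. For $u,p\in\mathbb R$, let $\mathcal J(u,p)$ be the unique number $J$ with
$$
\mathbb E\int_0^{F(\omega,u)-Jr}e^{ps}\,ds=0. \tag{2.2}
$$
Thus $\mathcal J(u,0)=\sigma(u)$. For $p\neq0$, equation (2.2) reads $\mathbb Ee^{p(F(\omega,u)-Jr)}=1$.

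**Definition 2.1.** Let $0<\kappa<\infty$. A *$\kappa$-slope over $\rho$* is a function $\varphi\in C^1[a,b]$, with $a<\rho<b$, such that:

- (S1) $\varphi(a)<\varphi(u)<\varphi(b)$ for $a<u<b$;
- (S2) $\varphi(b)-\varphi(a)>\kappa$;
- (S3) $\varphi(u)-\varphi(v)<\kappa$ for $a\leq u\leq v\leq b$.

With $\varphi$ ranging over all $\kappa$-slopes over $\rho$, define
$$
\Phi^+_\kappa(\rho)=\inf_\varphi\max_{u\in[a,b]}\mathcal J(u,\varphi'(u)),\qquad
\Phi^-_\kappa(\rho)=\sup_\varphi\min_{u\in[a,b]}\mathcal J(u,-\varphi'(u)).
$$

**Proposition 2.2.** *For $0<\kappa<\infty$ we have $\Phi^+_\kappa=\Phi^-_\kappa=:\Phi_\kappa$. This function is bounded and Lipschitz, with constants depending only on $R$ and $\Lambda$.*

We also set $\Phi_0=\sigma$.

**Theorem 2.3.** *The limit $\Phi_\infty=\lim_{\kappa\to\infty}\Phi_\kappa$ exists on $[0,1]$. Under (2.1), the following hold.*

1. *Suppose that $\mathbf h^N(0,\cdot)$ converges locally uniformly, in probability, to a deterministic function $\mathbf h_0$. Then $\mathbf h^N$ converges locally uniformly, in probability, to the viscosity solution of*
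$$
\partial_t\mathbf h=\Phi_\kappa(-\partial_X\mathbf h),\qquad\mathbf h(0,\cdot)=\mathbf h_0. \tag{2.3}
$$
2. *If $k/N\to\rho\in[0,1]$, then $\mathbb E\,|\varepsilon^{-1}j_{N,\varepsilon}(k)-\Phi_\kappa(\rho)|\to0$.*

The initial configuration may depend on the environment. Equation (2.3) is the integrated form of $\partial_t\rho+\partial_X\Phi_\kappa(\rho)=0$ with the entropy condition.

The formula for $\Phi_\kappa$ simplifies when $\sigma$ has a single hump. For $J>0$, and with $\sup\emptyset=0$, put
$$
\theta_J(u)=\sup\{\theta>0:\mathbb Ee^{\theta(Jr-F(\omega,u))}<1\},\qquad
J_\kappa=\sup\Big\{J>0:\int_0^1\theta_J(u)\,du>\kappa\Big\}.
$$
Also put $J_\infty=\max_{u\in[0,1]}\operatorname{ess\,inf}F(\omega,u)/r$.

**Corollary 2.4.** *Suppose that $\sigma\geq0$ and that $\{\sigma>J\}$ is an interval for every $J>0$. Then $\Phi_\kappa=\min\{\sigma,J_\kappa\}$ on $[0,1]$, for all $\kappa\in(0,\infty]$.*

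**Corollary 2.5.** *In the basic example, $\frac1{4r_{\max}}=J_\infty<J_\kappa<\frac1{4\mathbb Er}$ for $0<\kappa<\infty$. Hence $\Phi_\kappa=\sigma$ if and only if $\kappa=0$. Moreover,*
$$
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\mathbb E\left|\frac{j_{N,\varepsilon}(\lfloor\rho N\rfloor)}{\varepsilon}-\min\Big\{\frac{\rho(1-\rho)}{\mathbb Er},\frac1{4r_{\max}}\Big\}\right|=0 .
$$

### 2.1. Outline of the paper

- Sections 3 and 4 give notation and heuristics.
- Section 5 reduces Theorem 2.3 to Proposition 2.2, a comparison principle (Proposition 5.1) and a barrier construction (Proposition 5.2).
- Section 6 studies the flux. Its proofs of Proposition 2.2 and of the formulas for $\Phi_\kappa$ are deterministic.
- Sections 7 and 8 prove Propositions 5.1 and 5.2.

## 3. Notation

- $\mathbb P,\mathbb E$ refer to the environment, and $P^\omega,E^\omega$ to the dynamics in a fixed environment. "With high probability" means with probability tending to one along (2.1).
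- We write $F_x(u)=F(\omega_x,u)$ and $\mathfrak f_x(\eta)=\mathfrak a_x(\tau_x\eta)(\eta_x-\eta_{x+1})$.
- $L=L(R,\Lambda)>0$ is a common Lipschitz constant for $F(\omega,\cdot)$ and $F(\omega,\cdot)/r$. The constant $C_0=C_0(R,\Lambda)$ bounds both functions.
- We set $\Phi_0^\pm=\sigma$, $\Phi_\infty^+=\liminf_{\kappa\to\infty}\Phi_\kappa^+$ and $\Phi_\infty^-=\limsup_{\kappa\to\infty}\Phi_\kappa^-$.

The left side of (2.2) is strictly decreasing in $J$. It is nondecreasing in $p$, because $\int_0^g se^{ps}\,ds\geq0$ for either sign of $g$. This gives the following properties.

- $\mathcal J$ is continuous, nondecreasing in $p$, $L$-Lipschitz in $u$, and bounded by $C_0$. It vanishes for $u\notin(0,1)$.
- As $p\to+\infty$, it converges to $\mathcal J(u,\infty):=\operatorname{ess\,sup}F(\omega,u)/r$. As $p\to-\infty$, it converges to $\mathcal J(u,-\infty):=\operatorname{ess\,inf}F(\omega,u)/r$. Both limits are uniform in $u$, by the Lipschitz bound.

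## 4. Outline of the main arguments

This section is heuristic. The height function satisfies $r_x\mathscr Lh(x)=\eta_x-\eta_{x+1}+\varepsilon\mathfrak f_x$. In local equilibrium, a density profile $u$ carrying the current $\varepsilon J$ should therefore solve
$$
u_{x+1}=u_x+\varepsilon\big(F_x(u_x)-Jr_x\big). \tag{4.1}
$$
A profile that satisfies (4.1) with "$\geq$" should bound the current from above. Such a profile may move up freely, but it can move down only when the environment permits.

To carry the mean density $\rho$, we let the profile alternate between two levels $a<\rho<b$. The condition $\mathcal J(u,\varphi'(u))<J$ makes $\int^ue^{\varphi/\varepsilon}$ a Lyapunov function for (4.1). By (S1), the forward recursion then spends most of its time near $a$, and the backward recursion near $b$. By (S3), a descent from $b$ to $a$ takes $o(N)$ steps. By (S2), the ring contains no stretch that forces the profile from $a$ up to $b$.

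To compare $h$ with such a barrier $H$, we use the soft maximum $\sum_xe^{\lambda(h(x)-H(x))}$, with $\lambda$ a large multiple of $\varepsilon$. Diffusion gives this sum a negative drift wherever the slopes of $h$ and $H$ differ. That drift absorbs the resulting difference in flux. Smoothing $h$ over a large fixed scale makes the Itô term small, and a bounded corrector replaces $\mathfrak f_x$ by $F_x$.

## 5. Proof of Theorem 2.3

**Proposition 5.1.** *Fix $\delta,M>0$. There are $K,C,\varepsilon_0>0$, depending only on $\delta,M,R,\Lambda$, such that the following holds for $\varepsilon\leq\varepsilon_0$ and $N\geq1/\varepsilon$, in every environment and from every initial height function. Let $H_t(x)$, for $t\geq0$ and $x\in\mathbb Z$, be $C^1$ in $t$. Set $u_x=H_t(x-1)-H_t(x)$, and assume that for all $t$ and $x$,*
$$
|u_x|\leq M,\qquad|\partial_tH_t(x)|\leq M,\qquad|u_{x+1}-u_x|\leq M\varepsilon, \tag{5.1}
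$$
$$
r_x\,\partial_tH_t(x)\geq u_x-u_{x+1}+\varepsilon F_x(u_x)+\delta\varepsilon. \tag{5.2}
$$
*Then, with $\lambda=K\varepsilon$, for every $z\in\mathbb R$,*
$$
P^\omega\Big(\sup_{t\geq0,\,x\in\mathbb Z}\big(h_t(x)-H_t(x)\big)>z\Big)\leq C\varepsilon\,e^{-\lambda z}\sum_{x\in\mathbb Z}e^{\lambda(h_0(x)-H_0(x))}.
$$

**Proposition 5.2.** *Assume (2.1), and let $\rho\in[0,1]$ and $J>\Phi^+_\kappa(\rho)$. There is $M<\infty$ with the following property. Fix $\gamma>0$, and let $I$ be a deterministic interval of at most $N$ integers. With high probability, there is a sequence $(u_x)_{x\in I}$, depending only on the environment, such that $|u_x|\leq M$ and:*

- *whenever $x,x+1\in I$, we have $|u_{x+1}-u_x|\leq M\varepsilon$ and $u_{x+1}-u_x\geq\varepsilon(F_x(u_x)-Jr_x)$;*
- *for every interval $I'\subset I$, we have $|\sum_{x\in I'}(u_x-\rho)|\leq\gamma N$.*

### 5.1. Particle–hole symmetry

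The holes form a process of the same type, with drift $\mathfrak a(1-\eta)$ and height function $-h(x)-x$. For this process $F(\omega,u)$ becomes $-F(\omega,1-u)$, and $\mathcal J(u,p)$ becomes $-\mathcal J(1-u,-p)$. The map $\varphi\mapsto-\varphi(1-\cdot)$ preserves (S1)–(S3). Hence the value of $\Phi^+_\kappa(1-\rho)$ for the holes is $-\Phi^-_\kappa(\rho)$, for every $\kappa\in[0,\infty]$. Each upper bound below therefore gives a matching lower bound.

### 5.2. Tightness

Fix $\gamma>0$ and a site $x_0$, and take
$$
H_t(x)=h_0(x_0)+2\sqrt{\gamma^2N^2+(x-x_0)^2}+C_1\varepsilon t .
$$
Its second differences are at most $2/(\gamma N)=o(\varepsilon)$. So (5.1) and (5.2) hold with $\delta=1$, if $C_1=C_1(R,\Lambda)$ is large. Also $h_0(x)-H_0(x)\leq-|x-x_0|$. By Proposition 5.1 and symmetry, for large $N$ and all $z\geq0$,
$$
P^\omega\Big(\sup_{t\geq0}\big(|h_t(x_0)-h_0(x_0)|-C_1\varepsilon t\big)>(2\gamma+z)N\Big)\leq Ce^{-KN\varepsilon z}. \tag{5.3}
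$$

Apply (5.3) with $z=\gamma$, using the Markov property, at the points of a macroscopic space-time grid of mesh $\gamma$. Since $\mathbf h^N$ is $1$-Lipschitz in space, the laws of $\mathbf h^N$ are tight, and every limit point $\mathbf h$ is Lipschitz in $(t,X)$. This holds for arbitrary initial configurations.

### 5.3. Identification of limit points

**Lemma 5.3.** *There is $\nu=\nu(R,\Lambda)$ such that every limit point almost surely satisfies the following. For all $t\geq0$, $X\in\mathbb R$, $\rho\in[0,1]$ and $0<s\leq1/(8\nu)$,*
$$
\mathbf h(t+s,X)\leq s\Phi^+_\kappa(\rho)+\max_{|Y|\leq\nu s}\big(\mathbf h(t,X+Y)+\rho Y\big), \tag{5.4}
$$
$$
\mathbf h(t+s,X)\geq s\Phi^-_\kappa(\rho)+\min_{|Y|\leq\nu s}\big(\mathbf h(t,X+Y)+\rho Y\big). \tag{5.5}
$$

*Proof.* By symmetry and continuity, it suffices to prove (5.4) for fixed $t,X,\rho,s$, with $\Phi_\kappa^+(\rho)$ replaced by a fixed $J\in(\Phi^+_\kappa(\rho),C_0+1)$. Restart the process at time $Nt/\varepsilon$, and move the site $\lfloor NX\rfloor$ to the origin. Put $\ell=\nu s$ and
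$$
b_0=\max_{|Y|\leq\ell}\big(N^{-1}h_0(NY)+\rho Y\big).
$$

Fix $\gamma\in(0,1/8)$. Take $u$ and $M$ from Proposition 5.2 with $I=\{|x|\leq N/3\}$, and extend $u$ by constants outside $I$. Define $B$ by $B(0)=0$ and $B(x-1)-B(x)=u_x$. Let $q$ be smooth and convex, with $q=0$ on $(-\infty,0]$ and $q'=M+3$ on $[\gamma,\infty)$. For microscopic times $t'\geq0$, set
$$
H_{t'}(x)=Nb_0+B(x)+(J+\gamma)\varepsilon t'+N\sum_\pm q\Big(\frac{\pm x+\nu\varepsilon t'}N-\ell\Big).
$$

The bounds (5.1) hold with a larger constant. To check (5.2), let $Q\geq0$ be the sum of the two values of $q'$ at $(t',x)$. The $q$-terms change the slope by at most $Q+O(N^{-1})$, and the second difference by $O(N^{-1})$. They add $\nu\varepsilon Q$ to the time derivative. Hence the left side of (5.2), minus its first three terms on the right, is at least
$$
\varepsilon\big[r_x(J+\gamma)+(r_x\nu-L)Q-F_x(u_x)\big]+u_{x+1}-u_x-O(N^{-1}).
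$$
There are two cases.

- If $x,x+1\in I$ and $\nu\geq\Lambda L$, this is at least $\varepsilon\gamma/(2\Lambda)$, by Proposition 5.2 and $N^{-1}=o(\varepsilon)$.
- Otherwise $u_{x+1}=u_x$ and $|x|\geq N/4$, so $Q\geq1$. The same bound then holds if $\nu$ is large in terms of $L,C_0,\Lambda$.

This proves (5.2) with $\delta=\gamma/(2\Lambda)$.

At time $0$ we have
$$
h_0(x)+\rho x\leq Nb_0+(|x|-\ell N)_+,\qquad|B(x)+\rho x|\leq\gamma N+(M+1)(|x|-\ell N)_+ .
$$
Since $q(y)\geq(M+3)(y_+-\gamma)$, it follows that
$$
h_0(x)-H_0(x)\leq(M+4)\gamma N-(|x|-\ell N)_+ .
$$
Apply Proposition 5.1 with $z=(M+5)\gamma N$. The exceptional probability is at most $CN\varepsilon e^{-K\gamma N\varepsilon}$, which tends to zero.

At $x=0$ and $t'=Ns/\varepsilon$ the $q$-terms vanish. So, with high probability,
$$
N^{-1}h_{Ns/\varepsilon}(0)\leq b_0+(J+\gamma)s+(M+5)\gamma .
$$
The constant $M$ does not depend on $\gamma$. Pass to the limit and let $\gamma\to0$. ∎

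We first deduce that $\Phi_\infty$ exists. Take a sequence with $\kappa=\infty$ and initial data converging to $-\rho X$. Then (5.4) and (5.5) give $\Phi^-_\infty(\rho)\leq\Phi^+_\infty(\rho)$. By Proposition 2.2, this says that $\limsup_{\kappa\to\infty}\Phi_\kappa(\rho)\leq\liminf_{\kappa\to\infty}\Phi_\kappa(\rho)$. Thus $\Phi^\pm_\kappa=\Phi_\kappa$ on $[0,1]$, for every $\kappa\in[0,\infty]$.

Now let $\psi$ be smooth, and suppose that $\mathbf h-\psi$ has a local maximum at $(t,X)$, with $t>0$. The function $\mathbf h(t,\cdot)$ is nonincreasing and $1$-Lipschitz, so $\rho:=-\partial_X\psi(t,X)$ lies in $[0,1]$. Applying (5.4) between times $t-s$ and $t$ gives
$$
\psi(t,X)\leq s\Phi_\kappa(\rho)+\psi(t,X)-s\,\partial_t\psi(t,X)+o(s).
$$
Hence $\partial_t\psi\leq\Phi_\kappa(-\partial_X\psi)$ at $(t,X)$. Local minima are handled by (5.5), so $\mathbf h$ is a viscosity solution.

For a continuous Hamiltonian depending only on the gradient, there is at most one bounded uniformly continuous viscosity solution with given initial data [CL]. We apply this on finite time intervals to the periodic function $\mathbf h+\bar\rho X$, where $\bar\rho$ is the limiting mean density. This proves part 1 of the theorem.

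### 5.4. The stationary current

Start from the stationary measure with $k$ particles. For any limit point, $\mathbf h(t,X)+\rho X$ is periodic in $X$, and at $t=0$ it is bounded by $1$. Iterating (5.4) and (5.5) gives $|\mathbf h(t,0)-t\Phi_\kappa(\rho)|\leq1$.

By (5.3), the variables $\mathbf h^N(t,0)$ are uniformly integrable. Also $E^\omega\mathbf h^N(t,0)=t\,j_{N,\varepsilon}(k)/\varepsilon$. Jensen's inequality now gives
$$
\limsup\mathbb E\,|\varepsilon^{-1}j_{N,\varepsilon}(k)-\Phi_\kappa(\rho)|\leq1/t .
$$
Letting $t\to\infty$ proves part 2. ∎

## 6. Proofs of Proposition 2.2 and Corollaries 2.4 and 2.5

### 6.1. Proof of Proposition 2.2

Clearly $|\Phi_\kappa^\pm|\leq C_0$. Translating $\varphi$ shows that $\Phi^\pm_\kappa$ are $L$-Lipschitz on $\mathbb R$.

*Proof that $\Phi^-_\kappa\leq\Phi^+_\kappa$.* Otherwise there are $\kappa$-slopes $\varphi,\tilde\varphi$ over $\rho$ with $\mathcal J(u,\varphi'(u))<\mathcal J(u,-\tilde\varphi'(u))$ on the intersection of their intervals. By monotonicity in $p$, the sum $\varphi+\tilde\varphi$ is strictly decreasing there.

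If one interval contains the other, then on the smaller interval one function rises by more than $\kappa$, by (S2). The other falls by less than $\kappa$, by (S3). If neither interval contains the other, both functions rise across the intersection, by (S1). Each case is a contradiction.

*Proof that $\Phi^+_\kappa\leq\Phi^-_\kappa$.* Otherwise we can choose $J\neq0$ and $0<\delta<|J|$ such that, on some open set,
$$
\Phi^-_\kappa<J-4\delta,\qquad J+4\delta<\Phi^+_\kappa. \tag{6.1}
$$
Fix $P>\kappa L/\delta$. Let $p_0(u)$ be the unique root of $\mathcal J(u,p)+\delta p/P=J$, which is continuous in $u$. Let $p(u)$ be its projection onto $[-P,P]$, and put $\varphi(u)=\int_0^up$. Outside $[0,1]$ we have $p=P\operatorname{sign}J$.

Call an interval $[a,b]$ *ascending* if:

- $\varphi(a)\leq\varphi\leq\varphi(b)$ on $[a,b]$, and $\varphi(b)-\varphi(a)\geq\kappa$;
- $\varphi(u)-\varphi(v)\leq\kappa$ whenever $a\leq u\leq v\leq b$.

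Call it *descending* if the same holds for $-\varphi$.

We claim that all but finitely many points lie in the interior of an ascending or descending interval. Suppose $J>0$; for $J<0$, replace $\varphi$ by $-\varphi$. Scan from $-\infty$ until $\varphi$ first lies $\kappa$ below its running maximum, and mark a point where this maximum is attained. Continue until $\varphi$ first lies $\kappa$ above its running minimum since that mark, and mark a point where this minimum is attained. Repeat.

Since $\varphi$ is Lipschitz, and monotone on each side of $[0,1]$, there are finitely many marks. The intervals between consecutive marks are alternately descending and ascending. The unbounded pieces become ascending when truncated far enough away. This proves the claim.

Choose an unmarked point $\rho$ satisfying (6.1), and suppose that its interval $[a,b]$ is ascending. We show that $\mathcal J(u,p(u))\leq J+2\delta$ on $[a,b]$. If this failed at $u_0$, then $p(u_0)=-P$, because $p(u)>-P$ implies $\mathcal J(u,p(u))\leq J+\delta$. For $|u-u_0|\leq\delta/L$ we would then have $\mathcal J(u,-P)>J+\delta$, and so $p(u)=-P$. If $b-a\geq\delta/L$, then $\varphi$ would fall by more than $\kappa$ inside $[a,b]$. If $b-a<\delta/L$, it would be strictly decreasing on $[a,b]$. Both are impossible.

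For small $\gamma>0$, the function $\varphi(u)+\gamma u$ is a $\kappa$-slope over $\rho$, and $\mathcal J(u,p(u)+\gamma)\leq J+3\delta$ on $[a,b]$. Thus $\Phi^+_\kappa(\rho)\leq J+3\delta$, which contradicts (6.1). On a descending interval, the same argument with $-\varphi(u)+\gamma u$ gives $\Phi^-_\kappa(\rho)\geq J-3\delta$, again a contradiction. ∎

### 6.2. Proof of Corollary 2.4

For $\theta>0$, the inequality in the definition of $\theta_J(u)$ is equivalent to $\mathcal J(u,-\theta)>J$. So $\theta_J$ is lower semicontinuous, nonincreasing in $J$, and positive exactly on $\{\sigma>J\}$. First let $\kappa<\infty$.

Suppose that $\Phi_\kappa(\rho)>J>0$. Take a $\kappa$-slope with $\mathcal J(u,-\varphi'(u))>J$ on $[a,b]$. Then $\varphi'\leq\theta_J$, so (S2) gives $\int\theta_J>\kappa$, and hence $J\leq J_\kappa$. By (S1) we have $\varphi'(a),\varphi'(b)\geq0$. Therefore $\sigma(a),\sigma(b)>J$, and so $\sigma(\rho)>J$. This proves $\Phi_\kappa\leq\min\{\sigma,J_\kappa\}$.

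Conversely, let $0<J<\min\{\sigma(\rho),J_\kappa\}$, so that $\int\theta_J>\kappa$. By lower semicontinuity, there are an interval $[a,b]\subset\{\sigma>J\}$ around $\rho$ and a continuous function $\varphi'$ on it with $0<\varphi'<\theta_J$ and $\int_a^b\varphi'>\kappa$. Its primitive is a $\kappa$-slope, so $\Phi_\kappa(\rho)\geq J$. Taking $\varphi'$ to be a small positive constant on a long interval also gives $\Phi_\kappa\geq0$. This proves the formula for $\kappa<\infty$.

Finally, if $0<J<J_\infty$, then $\theta_J=\infty$ on an open set. If $J>J_\infty$, then $\theta_J$ is bounded, by the uniform convergence in Section 3. Hence $J_\kappa\to J_\infty$ as $\kappa\to\infty$. ∎

### 6.3. Proof of Corollary 2.5

Here $F(\omega,u)=u(1-u)$, so $J_\infty=1/(4r_{\max})$. As $J\uparrow1/(4\mathbb Er)$, the function $\theta_J$ stays bounded and its support shrinks to a point. Hence $J_\kappa<1/(4\mathbb Er)$.

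At $J=J_\infty$, the inequality defining $\theta_J(u)$ reads
$$
e^{\theta(u-1/2)^2}\,\mathbb Ee^{-\theta J_\infty(r_{\max}-r)}<1 .
$$
Since $r$ is non-constant, the expectation is at most $e^{-c}$ for all $\theta\geq1$, with some $c>0$. So $\theta_{J_\infty}(u)\geq\frac c2(u-\frac12)^{-2}$ near $u=\frac12$, and this is not integrable. Monotone convergence as $J\downarrow J_\infty$ gives $J_\kappa>J_\infty$.

If the iterated limit failed, we could choose $\varepsilon_n\to0$ and $N_n\geq e^{n/\varepsilon_n}$ along which Theorem 2.3 fails with $\kappa=\infty$. ∎

## 7. Homogenization tools

The environment is fixed in this section. Constants $C$ depend only on $R,\Lambda$ and, in Section 7.2, on $M$. Define two random walk generators,
$$
\mathcal Af(x)=c_x\big(f(x-1)-2f(x)+f(x+1)\big),
$$
$$
\mathcal Bf(x)=c_x\big(f(x+1)-f(x)\big)+c_{x-1}\big(f(x-1)-f(x)\big).
$$
The first is reversible for the weights $r_x$. If $Df(x)=f(x-1)-f(x)$, then $D\mathcal A=\mathcal BD$.

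Let $\mathscr L^0$ be the generator with $\varepsilon=0$, and let $P_t$ be its semigroup. Write $\nabla_zf(\eta)=f(\eta^{z,z+1})-f(\eta)$.

### 7.1. Local equilibrium from every configuration

**Lemma 7.1.** *Let $N>4R$ and $2\leq T\leq N^2$, and set $e_T=T^{-1/2}\log T$. For all $y$, $\eta$ and $s\geq0$,*
$$
\big|P_T\mathfrak f_y(\eta)-F_y\big((e^{T\mathcal B}\eta)_y\big)\big|\leq Ce_T,\qquad\sum_{z\in\mathbb T_N}\|\nabla_zP_s\mathfrak f_y\|_\infty\leq C .
$$

*Proof.* The function $\mathfrak f_y$ is a bounded linear combination of monomials $\eta^A=\prod_{x\in A}\eta_x$, with $A\subset[y-R,y+R]$. By the self-duality of symmetric exclusion [L, Chapter VIII], we have $P_s\eta^A=E\,\eta^{A_s}$, where $A_s$ is the set of occupied sites of the $\mathscr L^0$-process started from $A$. Each monomial $\eta^{A_s}$ is affected by at most $2|A|$ bonds. This gives the second bound.

For the first, let $m_t=e^{t\mathcal B}\eta$. Differentiating $E\prod_{x\in A_s}m_{T-s}(x)$ in $s$ gives
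$$
\prod_{x\in A}m_T(x)-P_T\eta^A=\int_0^TE\sum_{\{z,z+1\}\subset A_s}c_z\big(m_{T-s}(z+1)-m_{T-s}(z)\big)^2\prod_{x\in A_s\setminus\{z,z+1\}}m_{T-s}(x)\,ds .
$$
The right side is nonnegative. Using this fact for the initial configuration $\mathbf 1_A$ and the set $\{z,z+1\}$, we get
$$
P(z,z+1\in A_s)\leq P(z\in A_s)\,P(z+1\in A_s).
$$
By Lemma A.1(1), the sum of these probabilities over $z$ is at most $C(1+s)^{-1/2}$. By Lemma A.1(2), the integral above is then at most
$$
C\int_0^T(1+T-s)^{-1}(1+s)^{-1/2}\,ds\leq Ce_T .
$$
Lemma A.1(2) also shows that $\prod_{x\in A}m_T(x)=m_T(y)^{|A|}+O(T^{-1/2})$. Summing over the monomials completes the proof. ∎

### 7.2. Proof of Proposition 5.1

We choose $K$ large, then $T$ large, and finally $\varepsilon$ small. We may assume that the sum in the proposition is finite. Define the corrector
$$
\mathfrak g_y=\int_0^TP_s\mathfrak f_y\,ds .
$$
Then $\mathscr L^0\mathfrak g_y=P_T\mathfrak f_y-\mathfrak f_y$. By Lemma 7.1,
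$$
\|\mathfrak g_y\|_\infty+\sum_z\|\nabla_z\mathfrak g_y\|_\infty\leq CT,\qquad\mathscr L\mathfrak g_y=P_T\mathfrak f_y-\mathfrak f_y+O(\varepsilon T). \tag{7.1}
$$
Let $G=e^{T\mathcal A}$, acting on functions on $\mathbb Z$. Set
$$
w=h-H,\qquad W=G(w+\varepsilon c\,\mathfrak g),\qquad Z=\sum_{x\in\mathbb Z}r_xe^{\lambda W_x},
$$
where $c\,\mathfrak g$ denotes the sequence $c_y\mathfrak g_y$. Also set
$$
d=DGw=e^{T\mathcal B}(\eta-u).
$$
We have $|d|\leq M+1$, $|W-Gw|\leq C\varepsilon T$ and $|W-w|\leq CT$. In particular, $W$ is $C$-Lipschitz in $x$.

The difference $h_t-h_0$ is periodic and $\partial_tH$ is bounded. So the series for $Z$ converges at all times, and it may be differentiated term by term. We show that $(\partial_t+\mathscr L)Z\leq0$.

*Step 1: the drift of $W$.* We have $\mathscr Lh(y)=\mathcal Ah(y)+\varepsilon c_y\mathfrak f_y$. By (7.1),
$$
(\partial_t+\mathscr L)W=\mathcal AGw+G\big(\mathcal AH-\partial_tH+\varepsilon c\,P_T\mathfrak f\big)+O(\varepsilon^2T).
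$$
Assumption (5.2) says that $(\mathcal AH-\partial_tH)(y)\leq-\varepsilon c_y(F_y(u_y)+\delta)$. Assumption (5.1) gives $|e^{T\mathcal B}u-u|\leq C\varepsilon T$. So Lemma 7.1 implies
$$
P_T\mathfrak f_y-F_y(u_y)\leq L|d_y|+Ce_T+C\varepsilon T .
$$
Combining these bounds,
$$
(\partial_t+\mathscr L)W_x\leq(\mathcal AGw)_x+C\varepsilon(G|d|)_x-\varepsilon\delta/\Lambda+C\varepsilon e_T+C\varepsilon^2T. \tag{7.2}
$$

*Step 2: the jumps of $W$.* A jump across the ring bond $\{z,z+1\}$ changes $h$ by $\pm1$ on $z+N\mathbb Z$. It therefore changes $Gh(x)$ by $\pm G^N(x,z)$, where $G^N$ is the kernel of $e^{T\mathcal A}$ on the ring. We have $\sum_zG^N(x,z)=1$, and $G^N(x,z)\leq CT^{-1/2}$ by Lemma A.1(1).

Together with (7.1), this shows that each jump of $W_x$ has size at most $2$. It also shows that the squared jump sizes, summed over $z$, are at most $C(T^{-1/2}+\varepsilon^2T^2)$. Hence
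$$
(\partial_t+\mathscr L)e^{\lambda W_x}\leq e^{\lambda W_x}\big[\lambda(\partial_t+\mathscr L)W_x+C\lambda^2(T^{-1/2}+\varepsilon^2T^2)\big]. \tag{7.3}
$$

*Step 3: summation over $x$.* We have $r_x(\mathcal AGw)_x=d_x-d_{x+1}$ and $W_{x-1}-W_x=d_x+O(\varepsilon T)$. Summation by parts gives
$$
\lambda\sum_xr_xe^{\lambda W_x}(\mathcal AGw)_x=\lambda\sum_x\big(e^{\lambda W_x}-e^{\lambda W_{x-1}}\big)d_x\leq\sum_xe^{\lambda W_x}\big[-\lambda^2d_x^2+C\lambda^2(\varepsilon T+\lambda)\big].
$$
The kernel $G$ has exponential tails and $W$ is Lipschitz. Thus $Ge^{\lambda W}\leq2e^{\lambda W}$ once $\varepsilon$ is small in terms of $K$ and $T$. By the reversibility of $G$,
$$
C\lambda\varepsilon\sum_xr_xe^{\lambda W_x}(G|d|)_x\leq2C\lambda\varepsilon\sum_xr_xe^{\lambda W_x}|d_x|\leq\sum_xe^{\lambda W_x}\big[\lambda^2d_x^2+C'\varepsilon^2\big],
$$
where $C'$ does not depend on $K$ or $T$. The terms in $d_x^2$ cancel. Using (7.2), (7.3) and $\lambda=K\varepsilon$, we obtain
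$$
(\partial_t+\mathscr L)Z\leq\varepsilon^2\sum_xe^{\lambda W_x}\Big[C'-\frac{K\delta}{\Lambda^2}+CKe_T+CK^2T^{-1/2}+o(1)\Big].
$$
Here $o(1)\to0$ as $\varepsilon\to0$, with $K$ and $T$ fixed. The bracket is negative if we choose $K$, $T$ and $\varepsilon_0$ in that order.

Therefore $Z_t$ is a nonnegative local supermartingale, and hence a supermartingale. For small $\varepsilon$ we have $\lambda|W-w|\leq1$, so $Z_0\leq C\sum_xe^{\lambda w_0(x)}$. If $w_t(x)>z$ for some $x$, then summing over the sites within distance $1/\lambda$ of $x$ gives $Z_t\geq C^{-1}\lambda^{-1}e^{\lambda z}$. The maximal inequality for $Z$ completes the proof. ∎

## 8. Proof of Proposition 5.2

We may take $I=\{0,\dots,n\}$ with $n<N$. In this section we continue the environment beyond $I$ by independent copies. Constants may depend on $\rho$ and $J$. Set
$$
g_x(u)=F_x(u)-Jr_x,\qquad\Psi_x(u)=u+\varepsilon g_x(u).
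$$
For small $\varepsilon$, each $\Psi_x$ is an increasing bijection of $\mathbb R$.

We first choose $a<\rho<b$ and $\varphi\in C^1[a,b]$ with
$$
\max_{u\in[a,b]}\mathcal J(u,\varphi'(u))<J. \tag{8.1}
$$

- If $\kappa=0$, then $\sigma(\rho)<J$. Take $[a,b]$ short and $\varphi'$ a small positive constant.
- If $0<\kappa<\infty$, take a $\kappa$-slope satisfying (8.1), and put $\kappa_1=\kappa$.
- If $\kappa=\infty$, fix $J'\in(\Phi^+_\infty(\rho),J)$. Choose $\kappa_1<\infty$ with $\Phi^+_{\kappa_1}(\rho)<J'$ and with $\mathcal J(u,\infty)-\mathcal J(u,\kappa_1)<J-J'$ for all $u$. Take a $\kappa_1$-slope satisfying (8.1) with $J'$ in place of $J$.

Let $\Pi$ be the projection onto $[a,b]$. A *forward chain* solves $\alpha_{x+1}=\Pi\Psi_x(\alpha_x)$, and a *backward chain* solves $\beta_x=\Pi\Psi_x^{-1}(\beta_{x+1})$. Both recursions preserve order.

### 8.1. Preliminary estimates

**Lemma 8.1.** *Let $\psi\in C^1(\mathbb R)$ satisfy $\psi'\leq\varphi'$ on $[a,b]$, and put $V(u)=\int_a^ue^{\psi(s)/\varepsilon}ds$. There are $c,C>0$ such that, for small $\varepsilon$ and all $u\in[a,b]$,*
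$$
\mathbb EV(\Pi\Psi_x(u))-V(u)\leq-c\,\varepsilon e^{\psi(u)/\varepsilon}+C\varepsilon e^{\psi(a)/\varepsilon}.
$$

*Proof.* Uniformly in $u$ and $\omega_x$,
$$
V(\Psi_x(u))-V(u)=\varepsilon e^{\psi(u)/\varepsilon}\Big(\int_0^{g_x(u)}e^{\psi'(u)s}\,ds+o(1)\Big).
$$
By (8.1), compactness and monotonicity in $p$, the mean of the integral is at most $-2c$. Projecting at $b$ decreases $V$. Projecting at $a$ increases it by at most $C\varepsilon e^{\psi(a)/\varepsilon}$. ∎

**Lemma 8.2.** *With high probability, the forward chain with $\alpha_0=a$ stays strictly below $b$ on $I$.*

*Proof.* Let $\kappa<\infty$, and use Lemma 8.1 with $\psi$ a $C^1$ extension of $\varphi$. Then $V(\alpha_x)-C\varepsilon e^{\varphi(a)/\varepsilon}x$ is a supermartingale. Also $V\geq0$ on $[a,b]$ and $V(b)\geq c\,\varepsilon e^{\varphi(b)/\varepsilon}$. By optional stopping, the chain reaches $b$ with probability at most
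$$
CN\exp\big(-(\varphi(b)-\varphi(a))/\varepsilon\big).
$$
This tends to zero, because $\varphi(b)-\varphi(a)>\kappa$.

Now let $\kappa=\infty$. We claim that $\mathcal J(u_*,\infty)<J$ for some $u_*\in(a,b)$. If $(a,b)$ contains a point outside $[0,1]$, take that point, since $\mathcal J(u_*,p)$ does not depend on $p$ there. Otherwise $b-a\leq1$, so (S2) gives a point with $\varphi'(u_*)>\kappa_1$. The claim then follows from the choice of $\kappa_1$.

Thus $g_x(u_*)\leq0$ almost surely. By monotonicity, the chain never exceeds $u_*$. ∎

**Lemma 8.3.** *Let $\alpha^y$ be the forward chain with $\alpha^y_y=b$, and let $\beta$ be the backward chain with $\beta_n=b$. For every $\gamma>0$, with high probability, we have for all $0\leq y\leq z\leq n$ that*
$$
\sum_{x=y}^z(\alpha^y_x-\rho)\leq\gamma N,\qquad\sum_{x=y}^z(\rho-\beta_x)\leq\gamma N .
$$

*Proof.* Fix $\rho_-\in(a,\rho)$. We first find $\psi$ as in Lemma 8.1, and $\kappa'\geq0$, such that $\psi_-:=\min_{[\rho_-,b]}\psi$ satisfies
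$$
\psi(a)<\psi_-,\qquad\max_{[a,b]}\psi\leq\psi_-+\kappa',\qquad\varepsilon^{-1}e^{\kappa'/\varepsilon}=o(N). \tag{8.2}
$$

If $\kappa=0$, take $\psi$ increasing on $[a,\rho_-]$ and constant on $[\rho_-,b]$, with $\kappa'=0$.

If $\kappa>0$, let $\zeta(u)$ be the minimum of $\varphi$ on $[\max\{u,\rho_-\},b]$. This function is continuous and nondecreasing. The difference $\varphi-\zeta$ has minimum $0$ on $[\rho_-,b]$. It is negative at $a$ by (S1), and its maximum is less than $\kappa_1$ by (S3). Replace $\zeta$ by a close nondecreasing $C^1$ approximation, and let $\psi=\varphi-\zeta$. Then (8.2) holds with some $\kappa'<\kappa_1\leq\kappa$.

Let $m=\lceil K'\varepsilon^{-1}e^{\kappa'/\varepsilon}\rceil$, where $K'$ is a large constant. Summing Lemma 8.1 over $m$ steps gives
$$
c\,\varepsilon\sum_{x=0}^{m-1}\mathbb Ee^{\psi(\alpha_x^0)/\varepsilon}\leq V(b)+C\varepsilon m\,e^{\psi(a)/\varepsilon}.
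$$
By (8.2), it follows that
$$
\frac1m\sum_{x=0}^{m-1}\mathbb P(\alpha^0_x\geq\rho_-)\leq\frac C{K'}+o(1).
$$
So, for large $K'$, the i.i.d. block sums
$$
X_i=\sum_{x=im}^{(i+1)m-1}(\alpha^{im}_x-\rho)
$$
have nonpositive mean. They also satisfy $|X_i|\leq Cm$.

If $y\leq im\leq x$, then $\alpha^y_x\leq\alpha^{im}_x$. Hence each sum of the first kind in the lemma is at most
$$
Cm+2\max_{l\leq N/m}\Big|\sum_{i\leq l}(X_i-\mathbb EX_i)\Big| .
$$
By Doob's inequality, this has mean $O(m+\sqrt{Nm})$, which is $o(N)$.

For the backward chain, reverse space and replace $u$ by $-u$. The recursion then uses the increasing maps
$$
u\mapsto-\Psi_x^{-1}(-u)=u+\varepsilon g_x(-u)+O(\varepsilon^2)
$$
on $[-b,-a]$. The function $-\varphi(-u)$ is a slope over $-\rho$ of the same kind as $\varphi$, and its derivative is $\varphi'(-u)$. The $O(\varepsilon^2)$ term is absorbed by the $o(1)$ in Lemma 8.1. So the same argument proves the second bound. ∎

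### 8.2. Construction of the barrier

We work on the events of Lemmas 8.2 and 8.3, with $\gamma/4$ in place of $\gamma$. Let $\alpha$ be the chain of Lemma 8.2. Since $\alpha<b$, we have $\alpha_{x+1}\geq\Psi_x(\alpha_x)$.

Backward induction from $\beta_n=b$ now shows that $\beta_x>\alpha_x$. Indeed, $\beta_{x+1}>\alpha_{x+1}$ implies $\Psi_x^{-1}(\beta_{x+1})>\alpha_x\geq a$. In particular, the backward chain is never projected at $a$. Thus
$$
\Psi_x(\beta_x)\leq\beta_{x+1},\qquad\beta_{x+1}-\beta_x\leq(M_0-1)\varepsilon, \tag{8.3}
$$
where $M_0-1$ is a deterministic bound for $|g_x|$.

Set $u_0=a$ and $S_x=\sum_{y=0}^x(u_y-\rho)$. Define
$$
u_{x+1}=\begin{cases}\max\{\Psi_x(u_x),\,a\}&\text{if }S_x>0,\\[2pt] \min\{u_x+M_0\varepsilon,\,\beta_{x+1}\}&\text{if }S_x\leq0.\end{cases}
$$
By (8.3) and induction,
$$
a\leq u_x\leq\beta_x\leq b,\qquad u_{x+1}\geq\Psi_x(u_x),\qquad|u_{x+1}-u_x|\leq M_0\varepsilon .
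$$
These give all the pointwise requirements, with $M=\max\{M_0,|a|,|b|\}$. It remains to bound $S_z$.

Suppose that $S_z>0$, and let $[y,z]$ be the longest interval ending at $z$ on which $S>0$. On this interval $u$ is a forward chain, so $u\leq\alpha^y$. Lemma 8.3 gives $S_z\leq\gamma N/4$.

Suppose instead that $S_z\leq0$, and let $[y,z]$ be the longest interval ending at $z$ on which $S\leq0$. By (8.3), the gap $\beta-u$ shrinks there by at least $\varepsilon$ per step until it vanishes, and it then stays zero. Lemma 8.3 gives $S_z\geq-\gamma N/4-C/\varepsilon$.

Since $1/\varepsilon=o(N)$, we have $\max_z|S_z|\leq\gamma N/2$ for large $N$. This bounds the sum over every subinterval by $\gamma N$. ∎

## Appendix A. General estimates

**Lemma A.1.** *There is $C=C(\Lambda)$ such that the following hold in every environment.*

1. *For $0\leq t\leq N^2$, the kernels of $e^{t\mathcal A}$ and $e^{t\mathcal B}$ on $\mathbb T_N$ are at most $C(1+t)^{-1/2}$.*
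2. *For $f:\mathbb Z\to[0,1]$ and $t\geq0$, we have $|e^{t\mathcal B}f(x+1)-e^{t\mathcal B}f(x)|\leq C(1+t)^{-1/2}$.*

*Proof.* Both walks are reversible, with conductances and reversible weights in $[\Lambda^{-1},\Lambda]$. Part 1 is the standard on-diagonal bound that follows from Nash's inequality on the cycle; see [DS].

For part 2, run independent $\mathcal B$-walks from $x$ and $x+1$ until they meet, and run them together afterwards. The total resistance $\Delta_t$ between them is a nonnegative martingale. Its initial value and its jumps are at most $\Lambda$, and its predictable quadratic variation grows at rate at least $1/C$ until the meeting.

For $l\geq1$, let $\tau$ be the first time that $\Delta_t=0$ or $\Delta_t\geq l$. Optional stopping gives $P(\Delta_\tau\geq l)\leq\Lambda/l$ and $E\tau\leq CE\Delta_\tau^2\leq Cl$. So the walks have not met by time $t$ with probability at most $\Lambda/l+Cl/t$. For $t\geq1$ take $l=\sqrt t$; for $t<1$ the bound is trivial. ∎

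## References

[BB] C. Bahadoran, T. Bodineau. Quantitative estimates for the flux of TASEP with dilute site disorder. arXiv:1602.06718.

[BGRS] C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada. Euler hydrodynamics for attractive particle systems in random environment. *Ann. Inst. H. Poincaré Probab. Statist.* 50 (2014).

[CL] M. G. Crandall, P.-L. Lions. Viscosity solutions of Hamilton–Jacobi equations. *Trans. Amer. Math. Soc.* 277 (1983).

[D] A. Davini. Stochastic homogenization of nondegenerate viscous HJ equations in 1d. arXiv:2306.12145.

[DS] P. Diaconis, L. Saloff-Coste. Nash inequalities for finite Markov chains. *J. Theoret. Probab.* 9 (1996).

[E] L. C. Evans. The perturbed test function method for viscosity solutions of nonlinear PDE. *Proc. Roy. Soc. Edinburgh Sect. A* 111 (1989).

[F] A. Faggionato. Bulk diffusion of 1D exclusion process with bond disorder. arXiv:math/0601076.

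[FGS] A. Faggionato, N. Gantert, M. Salvi. Einstein relation and linear response in one-dimensional Mott variable-range hopping. arXiv:1708.09610.

[FK] J. Feng, T. G. Kurtz. *Large Deviations for Stochastic Processes.* AMS, 2006.

[FM] A. Faggionato, F. Martinelli. Hydrodynamic limit of a disordered lattice gas. *Probab. Theory Related Fields* 127 (2003).

[FT] J. Fritz, B. Tóth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. *Comm. Math. Phys.* 249 (2004).

[GMP] N. Gantert, P. Mathieu, A. Piatnitski. Einstein relation for reversible diffusions in a random environment. *Comm. Pure Appl. Math.* 65 (2012).

[HS] R. J. Harris, R. B. Stinchcombe. Disordered asymmetric simple exclusion process: mean-field treatment. arXiv:cond-mat/0403062.

[K] J. Krug. Phase separation in disordered exclusion models. *Braz. J. Phys.* 30 (2000).

[KLS] S. Katz, J. L. Lebowitz, H. Spohn. Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors. *J. Stat. Phys.* 34 (1984).

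[KY] E. Kosygina, A. Yilmaz. Homogenization of nonconvex viscous Hamilton–Jacobi equations in stationary ergodic media in one dimension. arXiv:2403.15963.

[L] T. M. Liggett. *Interacting Particle Systems.* Springer, 1985.

[N] K. Nagy. Symmetric random walk in random environment in one dimension. *Period. Math. Hungar.* 45 (2002).

[NP] J. Neveu, J. Pitman. Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion. *Séminaire de Probabilités XXIII* (1989).

[Q] J. Quastel. Bulk diffusion in a system with site disorder. *Ann. Probab.* 34 (2006).

[SA] I. Sakai, T. Akimoto. Symmetry breaking of current response in disordered exclusion processes. arXiv:2512.03316.

[Se] T. Seppäläinen. Existence of hydrodynamics for the totally asymmetric simple K-exclusion process. *Ann. Probab.* 27 (1999).

[Sl] A. Sly. Note on the flux for TASEP with general disorder. Preprint, 2016.

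[TB] G. Tripathy, M. Barma. Driven lattice gases with quenched disorder: exact results and different macroscopic regimes. arXiv:cond-mat/9711302.

[Y] K. Yang. KPZ equation from ASEP plus general speed-change drift. Preprint, 2024.
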